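\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sa}{\mathsf a}
\newcommand{\one}{\mathbf 1}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\ran}{Ran}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem*{hypos}{Hypotheses}

\title{Asymptotic completeness for quantum fields\\ with exponential interaction}
\author{Claude}
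\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove asymptotic completeness and absence of singular continuous spectrum for the spatially cut-off $\exp(\alpha\phi)_2$ model of H\o egh-Krohn. The result holds at all energies, for every coupling strength and in the whole subcritical range $\alpha^2<8\pi$. It follows from a criterion for Hamiltonians on Fock space which involves only a first order energy bound and the commutator with one annihilation operator.
\end{abstract}

\section{Introduction}

A quantum system is asymptotically complete if each of its states evolves, for large times, into a superposition of bound states accompanied by free particles. This property makes the scattering operator unitary and rules out singular continuous spectrum. In quantum field theory, where particles are created and destroyed, it is known for few models.

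This paper deals with a scalar field of mass $m>0$ on the line, with formal Hamiltonian
\begin{equation}\label{formal}
H=H_0+\iint :\!e^{\alpha\phi(x)}\!:\,g(x)\,dx\,d\nu(\alpha).
\end{equation}
Here $g\ge0$ is a space cutoff and $\nu$ is a finite positive measure on the charges $\alpha$. A point mass gives the exponential interaction, and a symmetric pair of point masses gives the massive sinh-Gordon interaction. We show that $H$ is asymptotically complete.

\medskip
The closest earlier work is the following.

The model was introduced by H\o egh-Krohn \cite{hk1}, and its infinite volume limit was studied by Albeverio and H\o egh-Krohn \cite{ahk}. Kahane's multiplicative chaos \cite{kahane}, see also \cite{ber}, gives a meaning to the Euclidean interaction for all $\alpha^2<8\pi$.

For polynomial interactions with a space cutoff, asymptotic fields were constructed in \cite{hk2}. Completeness was proved by Derezi\'nski and G\'erard \cite{dg2}; see \cite{dg1,ammari} for massive Pauli--Fierz and Nelson Hamiltonians, and \cite{gp} for an abstract class of polynomial interactions.

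Guillarmou, Kupiainen, Rhodes and Vargas \cite{gkrv} obtained the spectral resolution of the Liouville Hamiltonian. That is a massless model on a circle, in which scattering takes place in the zero mode of the field.

To our knowledge, completeness for \eqref{formal} has not been proved for any nonzero charge. The method of \cite{dg2,gp} bounds the interaction and its commutators by powers of the number operator, and these by powers of $H$, using higher order estimates \cite{rosen}. An exponential is not bounded by any power of the number operator. Moreover, for $\alpha^2\ge4\pi$ the time zero chaos degenerates, and $H$ can no longer be defined by adding it to $H_0$.

\subsection{Main results}

Let $\fh=L^2(\R)$, $p=-i\partial_x$ and $\omega=(p^2+m^2)^{1/2}$. We write $h_t=e^{-it\omega}h$, and $\fh_0$ for the set of $h\in\fh$ with compactly supported Fourier transform. Let $\cF$ be the bosonic Fock space over $\fh$, with vacuum $\Omega$, number operator $N$ and free Hamiltonian $H_0=\dG(\omega)$. Scalar products are antilinear in the first entry, and $a(h)$ is antilinear in $h$. We put $\Phi(h)=a^*(h)+a(h)$. The symbol $B^\sharp$ stands for $B$ or $B^*$.

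For a selfadjoint $H\ge0$ on $\cF$ we set
\[
P_E=\one(H\le E),\qquad \cF_E=\ran P_E,\qquad \cD=\bigcup_E\cF_E .
\]
The set of eigenvalues of $H$ is $\cE$, the closed span of its eigenvectors is $\cF_{pp}$, and its set of thresholds is
\[
\tau=\{\lambda+nm:\ \lambda\in\cE,\ n=1,2,\dots\}.
\]

\begin{definition}\label{def:ac}
$H$ is asymptotically complete if the following holds for both signs.
\begin{enumerate}
\item For $h\in\fh_0$ and $\psi\in\cD$ the limits
\[
a_\pm^\sharp(h)\psi=\lim_{t\to\pm\infty}e^{itH}a^\sharp(h_t)e^{-itH}\psi
\]
exist and belong to $\cD$.
\item The formula
\begin{equation}\label{wave}
W_\pm\big(\psi\otimes a^*(h_1)\cdots a^*(h_n)\Omega\big)=a_\pm^*(h_1)\cdots a_\pm^*(h_n)\psi ,
\end{equation}
for eigenvectors $\psi$ and arbitrary $h_1,\dots,h_n\in\fh_0$, defines a unitary operator $W_\pm:\cF_{pp}\otimes\cF\to\cF$ with $HW_\pm=W_\pm(H\otimes1+1\otimes H_0)$.
\end{enumerate}
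\end{definition}

To give a meaning to \eqref{formal}, we introduce a momentum cutoff $\kappa\in\mathbb N$:
\begin{gather*}
v_{\kappa,x}(y)=\frac1{2\pi}\int_{-\kappa}^{\kappa}\frac{e^{ik(y-x)}}{\sqrt{2\omega(k)}}\,dk,\qquad
U_\kappa(\alpha,x)=e^{\alpha\Phi(v_{\kappa,x})-\frac12\alpha^2\|v_{\kappa,x}\|^2},\\
V_\kappa=\iint U_\kappa(\alpha,x)\,g(x)\,dx\,d\nu(\alpha).
\end{gather*}
Let $H_\kappa$ be the form sum $H_0+V_\kappa$. These operators have a strong resolvent limit as $\kappa\to\infty$, see Proposition \ref{construction}. This limit is the Hamiltonian \eqref{formal}.

\begin{theorem}\label{main}
Let $\nu$ be a finite positive measure on $(-\sqrt{8\pi},\sqrt{8\pi})$, and let $g\ge0$ satisfy $\int(1+|x|)g(x)\,dx<\infty$. Then $H=\lim H_\kappa$ has the following properties.
\begin{enumerate}
\item $H$ is asymptotically complete. In particular, the scattering operator $W_+^*W_-$ is unitary.
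\item $\tau$ is closed and countable. A compact set disjoint from $\tau$ contains finitely many eigenvalues, counted with multiplicity.
\item $H$ has no singular continuous spectrum, $E_0=\inf\spec H$ is an eigenvalue, and
$\spec_{ac}H=\spec_{ess}H=[E_0+m,\infty)$.
\end{enumerate}
\end{theorem}

Our second result is the criterion behind Theorem \ref{main}. It does not require $H$ to be a sum of $H_0$ and an interaction.

\begin{hypos}[${\bf H}$]
There are a smooth function $w:\R\to\C^r$ and a positive measure $\rho$ on $\R$, with $\int(1+|x|)\,d\rho<\infty$, for which the following holds.
\begin{itemize}
\item[(H1):] $H\ge0$ is selfadjoint on $\cF$, and $H_0\le c(H+1)$ in the sense of forms for some $c>0$.
\item[(H2):] For $h\in\fh_0$ and $E\ge0$, the operator
\[
j_E(h):=P_E\big(Ha(h)-a(h)H+a(\omega h)\big)P_E
\]
satisfies $\|j_E(h)\|\le C_E\|w(p)h\|_{L^1(\rho)}$.
\item[(H3):] For $h\in\fh_0$ and $\Lambda\ge E\ge0$,
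\[
\|(H+1)^{-1/2}j_\Lambda(h)^\sharp P_E\|\le C_E\|w(p)h\|_{L^2(\rho)} .
\]
\end{itemize}
The constants $C_E$ do not depend on $h$ or $\Lambda$.
\end{hypos}

\begin{theorem}\label{abstract}
Assume (H1--3). Then $H$ has the three properties listed in Theorem \ref{main}.
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item By (H1), $a^\sharp(h)P_E$ is bounded, so $j_E(h)$ is well defined. It is the source term in the field equation, and it vanishes for $H=H_0$. For $h\in\fh_0$, the function $w(p)h$ is bounded and continuous.
\item No differentiability of $g$ and no higher order estimate is needed, and $C_E$ may grow arbitrarily fast with $E$.
\item As in \cite{dg2}, the space cutoff is not removed and embedded eigenvalues are not excluded.
\end{enumerate}
\end{remarks}

The main step is to show that a state without asymptotic particles is a superposition of eigenvectors. Along the free motion, the position of a particle with nonzero momentum is monotone in time. We use this to show that the state has, at late times, no distant particles with momentum bounded away from zero. This is an adaptation of Enss's decomposition into incoming and outgoing waves \cite{enss}. Compactness can then fail only through distant particles which are nearly at rest. Annihilating one of them lowers the energy by $m$, and this can be repeated only finitely often. The resulting induction parallels the proof of the Mourre estimate \cite{mourre} in \cite{dg1,dg2}. Compactness criteria based on annihilation operators are familiar from the theory of ground states, see \cite{gerard}.

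In Section \ref{sec:app} we construct the Hamiltonian and deduce Theorem \ref{main} from Theorem \ref{abstract}. Section \ref{sec:dyn} contains the construction of the asymptotic fields. Theorem \ref{abstract} is proved in Section \ref{sec:proof}. The estimates on the free one-particle motion are collected in the Appendix.

\section{Applications and verification of the hypotheses}\label{sec:app}

In this section $\nu$ is a finite positive measure carried by some interval $[-\alpha_0,\alpha_0]$, and $0\le g\in L^1(\R)$. We identify $\cF$ with a Gaussian space $L^2(\mu)$, so that $\Omega=1$ and $\Phi(h)$ is a multiplication operator for real valued $h$, see \cite{simon}. Then $V_\kappa$ is a nonnegative function which lies in every $L^q(\mu)$, $q<\infty$.

\subsection{The Hamiltonian}

Let $(\phi_t)_{t\in\R}$ be the Euclidean free field, with covariance $(-\Delta+m^2)^{-1}$ on $\R^2$. The isometries $J_tF=F(\phi_t)$ are strongly continuous in $t$, and $J_0^*J_t=e^{-tH_0}$ for $t\ge0$. The Feynman--Kac--Nelson formula \cite{simon} reads
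\begin{equation}\label{fkn}
e^{-tH_\kappa}=J_0^*\,e^{-A_\kappa(t)}J_t,\qquad A_\kappa(t)=\int_0^tV_\kappa(\phi_s)\,ds .
\end{equation}
In particular, we have the pointwise bound
\begin{equation}\label{dom}
|e^{-tH_\kappa}F|\le e^{-tH_0}|F| .
\end{equation}

\begin{proposition}\label{construction}
$H_\kappa$ converges in the strong resolvent sense to a selfadjoint operator $H\ge H_0$.
\end{proposition}

\begin{proof}
The parts of the Euclidean field belonging to disjoint ranges of $|k|$ are independent. Hence $A_\kappa(t)$ is a nonnegative martingale in $\kappa$, with mean $t\,\nu(\R)\int g$. It converges almost surely to a variable $A(t)$ whose mean is at most this number.

By dominated convergence, $e^{-tH_\kappa}$ converges strongly to $J_0^*e^{-A(t)}J_t$. The limit is therefore a semigroup of selfadjoint contractions. It is strongly continuous because $A(t)\to0$ in probability as $t\to0$. Write it as $e^{-tH}$. Taking Laplace transforms gives strong resolvent convergence. The inequality $(H_\kappa+1)^{-1}\le(H_0+1)^{-1}$ passes to the limit, so $H\ge H_0$.
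\end{proof}

\begin{remark}
For $\alpha^2<8\pi$, the Wick exponentials of the mollified Euclidean field, integrated over a bounded rectangle, converge in $L^1$. Their limit is the multiplicative chaos $M_\alpha$, a random measure whose mean is Lebesgue measure \cite{kahane,ber}. Conditioning on the modes $|k|\le\kappa$ turns $M_\alpha$ into the measure with density $U_\kappa$. Under the assumptions of Theorem \ref{main} we thus have
\[
A(t)=\int d\nu(\alpha)\int_{[0,t]\times\R}g\,dM_\alpha .
\]
The restriction $\alpha^2<8\pi$ is used only for this identification, which ensures that the interaction survives the limit.
\end{remark}

\subsection{Estimates on the interaction}

\begin{lemma}\label{local}
There is a constant $B$, depending only on $m$ and $\alpha_0$, such that
$\|U_\kappa(\alpha,x)^{1/2}e^{-H_\kappa}\|\le B$ for all $\kappa$, $x$ and $|\alpha|\le\alpha_0$.
\end{lemma}

\begin{proof}
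By \eqref{dom}, we may replace $H_\kappa$ by $H_0$. Put $f=\alpha e^{-\omega}v_{\kappa,x}$. Its norm is bounded uniformly in $\kappa,x,\alpha$. For a finite particle vector $F$, Wick ordering gives
\[
\|U_\kappa^{1/2}e^{-H_0}F\|=\|e^{a(\alpha v_{\kappa,x})}e^{-H_0}F\|=\|e^{-H_0}e^{a(f)}F\|\le\sum_{n\ge0}\frac{\|e^{-mN}a(f)^nF\|}{n!} .
\]
With $q=e^{-2m}$ we have
\[
\|e^{-mN}a(f)^n\|^2\le\|f\|^{2n}\,n!\,\sup_{l\ge0}\binom{l+n}{n}q^l\le\frac{\|f\|^{2n}\,n!}{(1-q)^{n+1}} .
\]
So the series is bounded by $B\|F\|$. Since $U_\kappa^{1/2}$ is closed, the bound extends to all $F$.
\end{proof}

\begin{lemma}\label{comm}
Let $h\in\fh_0$ have momentum support in $[-\kappa,\kappa]$. Put $u=(2\omega)^{-1/2}h$ and
\[
V_\kappa'(h)=\iint\alpha\,\overline{u(x)}\,U_\kappa(\alpha,x)\,g(x)\,dx\,d\nu(\alpha).
\]
Then, for $\psi,\psi'\in\ran e^{-H_\kappa}$,
\begin{equation}\label{eq:comm}
\bra H_\kappa\psi',a(h)\psi\ket-\bra a^*(h)\psi',H_\kappa\psi\ket+\bra\psi',a(\omega h)\psi\ket=-\bra\psi',V_\kappa'(h)\psi\ket .
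\end{equation}
\end{lemma}

\begin{proof}
By antilinearity we may take $h$ real. We have $mN\le H_\kappa$, $V_\kappa\le H_\kappa$ and $|V'_\kappa(h)|\le\alpha_0\|u\|_\infty V_\kappa$. Both sides of \eqref{eq:comm} are thus continuous in the graph norm of $H_\kappa$, and we may assume $\psi,\psi'\in e^{-H_\kappa}L^\infty(\mu)$.

These functions are bounded, by \eqref{dom}. Hence $V_\kappa\psi\in L^2(\mu)$. Testing against polynomials in the fields $\Phi(f)$, $f\in\fh_0$ real, which form a core for $H_0$, we find $\psi\in D(H_0)$ and $H_\kappa\psi=H_0\psi+V_\kappa\psi$. The same holds for $\psi'$.

As forms on $D(H_0)$ we have $[H_0,a(h)]=-a(\omega h)$. The left side of \eqref{eq:comm} therefore equals
\[
-\int V_\kappa\Big(\overline{a^*(h)\psi'}\;\psi-\overline{\psi'}\;a(h)\psi\Big)\,d\mu .
\]
The space $D(N^{1/2})\cap L^\infty(\mu)$ is an algebra on which $a(h)$ obeys the Leibniz rule, see \cite[Chapter 1]{nualart}. Since $a^*(h)=\Phi(h)-a(h)$, the bracket equals $a^*(h)(\overline{\psi'}\psi)$. Finally $V_\kappa$, viewed as a vector of $\cF$, is an integral of exponential vectors. It lies in $D(N^{1/2})$ and satisfies $a(h)V_\kappa=V_\kappa'(h)$. This proves \eqref{eq:comm}.
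\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:verify}

We check (H1--3) with $w=(2\omega)^{-1/2}$ and $d\rho=\nu(\R)\,g\,dx$, so that Theorem \ref{abstract} applies. Proposition \ref{construction} gives (H1).

Let $\psi,\psi'\in\cF_\Lambda$ and put $\psi_\kappa=e^{-H_\kappa}e^H\psi$, $\psi'_\kappa=e^{-H_\kappa}e^H\psi'$. Strong resolvent convergence yields $\psi_\kappa\to\psi$ and $H_\kappa\psi_\kappa\to H\psi$. As $mN\le H_\kappa$, the vectors $a^\sharp(f)\psi_\kappa$ are bounded for each $f\in\fh$. So they converge weakly to $a^\sharp(f)\psi$. The same applies to $\psi'$.

We may now let $\kappa\to\infty$ on the left side of \eqref{eq:comm}. With $u=w(p)h$, this gives
\begin{equation}\label{limit}
|\bra\psi',j_\Lambda(h)^\sharp\psi\ket|\le\alpha_0\liminf_{\kappa\to\infty}\iint|u(x)|\,\|U_\kappa^{1/2}\psi'_\kappa\|\,\|U_\kappa^{1/2}\psi_\kappa\|\,g\,dx\,d\nu .
\end{equation}
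The adjoint is included because the right side is symmetric in $\psi,\psi'$.

Let $\psi\in\cF_E$. By Lemma \ref{local}, $\|U_\kappa^{1/2}\psi_\kappa\|\le Be^E\|\psi\|$. For $\Lambda=E$ we use the same bound for $\psi'$, and \eqref{limit} becomes (H2). For general $\Lambda$ we use instead
\begin{equation}\label{positive}
\iint\|U_\kappa^{1/2}\psi'_\kappa\|^2\,g\,dx\,d\nu=\bra\psi'_\kappa,V_\kappa\psi'_\kappa\ket\le\bra\psi'_\kappa,H_\kappa\psi'_\kappa\ket\longrightarrow\bra\psi',H\psi'\ket .
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{limit} is at most
$\alpha_0Be^E\|u\|_{L^2(\rho)}\|H^{1/2}\psi'\|\,\|\psi\|$.
This is (H3). \qed

\subsection{Renormalized couplings}

At and above the critical charge, a nontrivial limit calls for a coupling constant which diverges with $\kappa$. The criterion applies whenever such a limit exists.

\begin{proposition}
Let $g$ be supported in a compact interval $I$, let $\alpha_0$ be arbitrary and let $\lambda_\kappa\ge0$. Suppose that $H_0+\lambda_\kappa V_\kappa$ converges in the strong resolvent sense, along a sequence $\kappa\to\infty$, to a selfadjoint operator $H$ on $\cF$. Then $H$ has the three properties listed in Theorem \ref{main}.
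\end{proposition}

\begin{proof}
As before $H\ge H_0$, and \eqref{limit} and \eqref{positive} hold with $\nu$ replaced by $\lambda_\kappa\nu$. Using \eqref{positive} for both vectors, we obtain
\[
|\bra\psi',j_\Lambda(h)^\sharp\psi\ket|\le\alpha_0\sup_I|u|\;\|H^{1/2}\psi'\|\,\|H^{1/2}\psi\| .
\]
We have $\sup_I|u|\le C\int_I(|u|+|u'|)\,dx$. So (H2) and (H3) hold with $w(k)=(2\omega(k))^{-1/2}(1,ik)$ and with $\rho$ the Lebesgue measure on $I$.
\end{proof}

\section{Dynamics}\label{sec:dyn}

From now on $H$ is any operator satisfying (H1--3).

\subsection{First estimates}

Fix an orthonormal basis $(e_i)$ of $\fh$. For $\psi\in D(N^{1/2})$ let
\[
\sa\psi=\sum_ia(e_i)\psi\otimes e_i\in\cF\otimes\fh .
\]
This vector does not depend on the basis. We identify an operator on one tensor factor with its extension to the product. For bounded operators $B$ on $\cF$ and $b$ on $\fh$,
\begin{equation}\label{basis}
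\|Bb\,\sa\psi\|^2=\sum_i\|Ba(b^*e_i)\psi\|^2,\qquad \|b\,\sa\psi\|^2=\bra\psi,\dG(b^*b)\psi\ket .
\end{equation}
Hypothesis (H1) gives
\begin{equation}\label{first}
\|\omega^{1/2}\sa P_E\|\le C_E,\qquad \|a^\sharp(h)P_E\|\le C_E\|h\| .
\end{equation}

\begin{lemma}\label{tail}
Let $E,K>0$, and let $h$ have momentum support in $[-K,K]$. Then
\[
\|(H+1)^{1/2}a^\sharp(h)P_E\|\le C_{E,K}\|h\|,\qquad
\|(H+1)^{1/2}\,\one(|p|\le K)\,\sa P_E\|\le C_{E,K}.
\]
\end{lemma}

\begin{proof}
For $\psi\in\cF_E$ and $\Lambda\ge E$,
\[
(H+1)P_\Lambda a(h)\psi=P_\Lambda a(h)(H+1)\psi-P_\Lambda a(\omega h)\psi+j_\Lambda(h)\psi .
\]
The same identity holds for $a^*$ and $j_\Lambda^*$, with the signs of the last two terms reversed. Apply $(H+1)^{-1/2}$, use (H3) and let $\Lambda\to\infty$:
\begin{equation}\label{tail1}
\|(H+1)^{1/2}a^\sharp(h)\psi\|\le\|a^\sharp(h)(H+1)\psi\|+\|a^\sharp(\omega h)\psi\|+C_E\|w(p)h\|_{L^2(\rho)}\|\psi\| .
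\end{equation}
If $(f_i)$ is an orthonormal basis of $\ran\one(|p|\le K)$, then for every $x$
\[
\sum_i|(w(p)f_i)(x)|^2=\frac1{2\pi}\int_{-K}^K|w(k)|^2\,dk .
\]
As $\rho$ is finite, \eqref{first} and \eqref{tail1} give the first bound. For the second, sum the squares of \eqref{tail1} over $h=f_i$, with $a^\sharp=a$, and use \eqref{basis} and \eqref{first}.
\end{proof}

\subsection{Asymptotic fields}

Put $a_t^\sharp(h)=e^{itH}a^\sharp(h_t)e^{-itH}$. For $h\in\fh_0$, the derivative of $P_\Lambda a_t(h)P_\Lambda$ is $ie^{itH}j_\Lambda(h_t)e^{-itH}$. By (H2), for $s<s'$,
\begin{equation}\label{cook}
\|P_\Lambda(a_{s'}(h)-a_s(h))P_\Lambda\|\le C_\Lambda\int_s^{s'}\|w(p)h_t\|_{L^1(\rho)}\,dt .
\end{equation}

\begin{proposition}\label{fields}
For all $h\in\fh$ and $E\ge0$, the operators $a_t^\sharp(h)P_E$ converge in norm as $t\to\pm\infty$. The limits satisfy
\begin{equation}\label{cov}
e^{isH}a_\pm^\sharp(h)\psi=a_\pm^\sharp(e^{is\omega}h)e^{isH}\psi,\qquad\psi\in\cD,\ s\in\R .
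\end{equation}
For $h\in\fh_0$, they leave $\cD$ invariant and obey the canonical commutation relations there. Moreover, $a_\pm(h)\cF_E\subset\cF_{E-m}$.
\end{proposition}

\begin{proof}
Suppose first that $\hat h\in C_c^\infty(\R\setminus\{0\})$. By \eqref{cook} and Lemma \ref{free}(1), $P_\Lambda a_t(h)P_\Lambda$ and its adjoint converge in norm for each $\Lambda$. By Lemma \ref{tail}, $\|(1-P_\Lambda)a_t^\sharp(h)P_E\|\le C\Lambda^{-1/2}$ uniformly in $t$. Convergence follows, and \eqref{first} extends it to all $h$. Relation \eqref{cov} is obtained by shifting $t$.

Let $h\in\fh_0$ and $\psi\in\cF_E$, and let $\omega\le E'$ on the support of $\hat h$. The right side of \eqref{cov} extends to an entire function of $s$; in the antilinear case, write it as $a_\pm(e^{i\bar s\omega}h)e^{isH}\psi$. At $s=-iy$ with $y>0$ we find
\begin{align*}
\|e^{yH}a_\pm(h)\psi\|&=\|a_\pm(e^{-y\omega}h)e^{yH}\psi\|\le Ce^{y(E-m)},\\
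\|e^{yH}a^*_\pm(h)\psi\|&=\|a^*_\pm(e^{y\omega}h)e^{yH}\psi\|\le Ce^{y(E+E')} .
\end{align*}
Letting $y\to\infty$ gives $a_\pm(h)\psi\in\cF_{E-m}$ and $a_\pm^*(h)\psi\in\cF_{E+E'}$.

At finite $t$, the commutation relations hold as identities between scalar products of vectors $a_t^\sharp(h)\psi$, $\psi\in\cD$. They pass to the limit. Since $\cD$ is invariant, they then hold as operator identities.
\end{proof}

\subsection{Asymptotic vacua}

The space $\{\psi\in\cF_E: a_\pm(h)\psi=0\text{ for all }h\in\fh_0\}$ is closed, and it reduces $H$ by \eqref{cov}. Let $\cK_\pm$ be the closure of the union of these spaces over $E$. It reduces $H$, and its intersection with $\cF_E$ is the space just described. The next statement is proved by the standard argument for massive fields, see \cite{hk2,dg2}.

\begin{proposition}\label{fock}
We have $\cF_{pp}\subset\cK_\pm$. Formula \eqref{wave}, with $\psi\in\cK_\pm\cap\cD$, defines a unitary operator from $\cK_\pm\otimes\cF$ onto $\cF$ which intertwines $H\otimes1+1\otimes H_0$ and $H$.
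\end{proposition}

\begin{proof}
For an eigenvector $\psi$ we have $\|a_t(h)\psi\|=\|a(h_t)\psi\|$. This tends to zero, because $h_t\to0$ weakly and $f\mapsto a(f)\psi$ is a Hilbert--Schmidt map.

The commutation relations show that \eqref{wave} defines an isometry, and \eqref{cov} gives the intertwining property. Its range $\mathcal R$ therefore reduces $H$. Suppose that $\mathcal R^\perp\neq\{0\}$, and pick a nonzero $\psi\in\mathcal R^\perp\cap\cD$. The operators $a_\pm(h)$, $h\in\fh_0$, preserve $\mathcal R^\perp\cap\cD$ and lower the energy bound by $m$. Since $H\ge0$, there is a longest product of them, possibly empty, which does not annihilate $\psi$. It maps $\psi$ to a nonzero vector of $\cK_\pm\cap\mathcal R^\perp$. This contradicts $\cK_\pm\subset\mathcal R$.
\end{proof}

\section{Proof of Theorem \ref{abstract}}\label{sec:proof}

By Proposition \ref{fock}, completeness amounts to $\cK_\pm=\cF_{pp}$. We will show that the spectrum of $H$ on $\cK_\pm$ is countable. We treat $\cK_+$; for $\cK_-$ one reverses the direction of time.

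\subsection{Slow sequences}

Let $F_R=\one(|x|>R)$. For each integer $l\ge2$ fix $\chi_l\in C_c^\infty(\R\setminus\{0\})$ with $0\le\chi_l\le1$ and $\chi_l(k)=1$ for $1/l\le|k|\le l$.

We consider vectors $\Psi\in\cF\otimes\cG$, where $\cG$ is an auxiliary Hilbert space. It will store the particles which have been annihilated. The operators $H$, $N$ and $\sa$ act on the factor $\cF$. Formulas \eqref{basis} and all the operator bounds above remain valid. For a bounded operator $b$ on $\fh$ and $M\in\mathbb N$, set
\[
\mathcal N_M(b,\Psi)=\|b\,\sa\,\one(N\le M)\Psi\| .
\]
This is a seminorm in each argument. It is bounded by $\|b\,\sa\Psi\|$ and by $\sqrt M\,\|b\|\,\|\Psi\|$.

\begin{definition}
A sequence of unit vectors $\Psi_n\in\cF\otimes\cG$ is slow at $\lambda\in\R$ if
\begin{itemize}
\item[(a)] $\one(|H-\lambda|>\epsilon)\Psi_n\to0$ for every $\epsilon>0$;
\item[(b)] $\displaystyle\lim_{R\to\infty}\limsup_{n\to\infty}\mathcal N_M(F_R\chi_l(p),\Psi_n)=0$ for all $M$ and $l$.
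\end{itemize}
We denote by $\Sigma$ the set of $\lambda$ at which a slow sequence exists, for some $\cG$.
\end{definition}

By (a), $\Sigma\subset[0,\infty)$. Both conditions are preserved if we pass to a subsequence, or change $\Psi_n$ by vectors tending to zero.

\subsection{Particles with nonzero velocity}

\begin{proposition}\label{fast}
Let $\psi_n\in\cK_+\cap\cF_E$ be unit vectors with $(H-\lambda)\psi_n\to0$. Then there are times $T_n\ge0$ such that $e^{-iT_nH}\psi_n$ is slow at $\lambda$. In particular, $\spec(H|_{\cK_+})\subset\Sigma$.
\end{proposition}

\begin{proof}
Fix a unit vector $\psi\in\cK_+\cap\cF_E$ and $T\ge0$. Put $\psi^T=e^{-iTH}\psi$, which also belongs to $\cK_+\cap\cF_E$. For $\sigma=\pm1$ let $\chi_{l,\sigma}(k)=\chi_l(k)\one(\sigma k>0)$. We split
\[
F_R\,\chi_{l,\sigma}(p)=b_R^++b_R^-,\qquad b_R^\pm=\one(\pm\sigma x>R)\,\chi_{l,\sigma}(p),
\]
into an outgoing and an incoming part. Let $\delta^\pm_{l,\sigma}(R)$ be the quantities of Lemma \ref{free}(3), and let $\Lambda\ge E$.

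\emph{Outgoing part.} Take $h=(b_R^+)^*e_i$. Since $a_+(h)\psi^T=0$, estimate \eqref{cook} on $[0,\infty)$ gives
\[
\|P_\Lambda a(h)\psi^T\|\le C_\Lambda\int_0^\infty\|w(p)h_t\|_{L^1(\rho)}\,dt .
\]
Taking the $\ell^2$ norm in $i$ and using \eqref{basis}, we get
\[
\|P_\Lambda b_R^+\sa\psi^T\|\le C_\Lambda\delta_{l,\sigma}^+(R).
\]

\emph{Incoming part.} Take $h=(b_R^-)^*e_i$. We have $a_{-T}(h)\psi^T=e^{-iTH}a(e^{iT\omega}h)\psi$. So \eqref{cook} on $[-T,0]$ gives
\[
\|P_\Lambda a(h)\psi^T\|\le\|a(e^{iT\omega}h)\psi\|+C_\Lambda\int_{-\infty}^0\|w(p)h_t\|_{L^1(\rho)}\,dt ,
\]
and therefore
\[
\|P_\Lambda b_R^-\sa\psi^T\|\le\|b_R^-e^{-iT\omega}\sa\psi\|+C_\Lambda\delta_{l,\sigma}^-(R).
\]

\emph{High energies.} Lemma \ref{tail} gives
$\|(1-P_\Lambda)F_R\chi_l(p)\sa\psi^T\|\le C_{E,l}\Lambda^{-1/2}$.

Together, the three estimates yield
\begin{equation}\label{key}
\|F_R\,\chi_l(p)\,\sa\psi^T\|\le\eta_l(R)+r_l(\psi,T),
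\end{equation}
where
\begin{align*}
\eta_l(R)&=\inf_{\Lambda>E}\Big(C_{E,l}\Lambda^{-1/2}+C_\Lambda\sum_\sigma\big(\delta^+_{l,\sigma}(R)+\delta^-_{l,\sigma}(R)\big)\Big),\\
r_l(\psi,T)&=\sum_\sigma\|\one(\sigma x<0)\,\chi_{l,\sigma}(p)\,e^{-iT\omega}\,\sa\psi\| .
\end{align*}
The first quantity does not depend on $\psi$ or $T$, and tends to zero as $R\to\infty$ by Lemma \ref{free}(3). The second does not depend on $R$, and tends to zero as $T\to\infty$ by Lemma \ref{free}(2).

Choose $T_n$ so that $r_l(\psi_n,T_n)\le1/n$ for all $l\le n$. Then \eqref{key} gives (b), and (a) is clear. The last assertion follows by choosing unit vectors of $\cK_+$ with spectral support in $[\lambda-1/n,\lambda+1/n]$.
\end{proof}

\subsection{Removal of a particle at rest}

We call a sequence $\Psi_n\in\cF\otimes\cG$ \emph{tight} if for every $\epsilon>0$ there is a compact operator $Q$ on $\cF$ with $\limsup_n\|(1-Q)\Psi_n\|\le\epsilon$.

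\begin{proposition}\label{slow}
Let $(\Psi_n)$ be slow at $\lambda$.
\begin{enumerate}
\item If $(\Psi_n)$ is tight, then $\lambda\in\cE$.
\item If $(\Psi_n)$ is not tight, then $\lambda-m\in\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
After changing $\Psi_n$ by vectors tending to zero, we may assume that
\[
\Psi_n=\one(|H-\lambda|\le\epsilon_n)\Psi_n,\qquad 1\ge\epsilon_n\to0 .
\]
So \eqref{first} and (H3) apply with $E=\lambda+1$.

If $\lambda\notin\cE$, then $\one(|H-\lambda|\le\epsilon_n)\to0$ strongly on $\cF$. Hence $\|Q\one(|H-\lambda|\le\epsilon_n)\|\to0$ for every compact $Q$. Thus $Q\Psi_n\to0$, and the sequence is not tight. This proves the first assertion. For the second, assume that $(\Psi_n)$ is not tight.

\medskip
\emph{Step 1: some particle is far away.} The operator $(1-F_R)\one(|p|\le K)$ is compact on $\fh$. Therefore
\[
Q=\one(N\le M)\,\Gamma(1-F_R)\,\Gamma(\one(|p|\le K))
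\]
is compact on $\cF$. For an orthogonal projection $b$ one has $1-\Gamma(1-b)\le\dG(b)$. With \eqref{basis} and \eqref{first}, this gives
\[
\|(1-Q)\Psi_n\|\le CM^{-1/2}+\mathcal N_M(F_R,\Psi_n)+CK^{-1/2}.
\]
The middle term decreases with $R$. Since the sequence is not tight, there are $M_0$ and $c_0>0$ such that
\begin{equation}\label{far}
\limsup_n\mathcal N_{M_0}(F_R,\Psi_n)\ge4c_0\qquad\text{for all }R .
\end{equation}

\emph{Step 2: this particle is nearly at rest.} Write $1=\zeta_l+\chi_l+\xi_l$, where $\zeta_l$ is supported in $|k|\le1/l$ and $\xi_l$ in $|k|\ge l$. By \eqref{first}, $\|\xi_l(p)\sa\Psi_n\|\le Cl^{-1/2}$, which is at most $c_0$ for large $l$. For each such $l$, condition (b) and \eqref{far} imply
\begin{equation}\label{rest}
\limsup_n\|F_R\,\zeta_l(p)\,\sa\Psi_n\|\ge2c_0
\end{equation}
for all sufficiently large $R$.

\medskip
\emph{Step 3: annihilating it lowers the energy by $m$.} Put $b=F_R\zeta_l(p)$ and
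\[
\Xi=b\,\sa\Psi_n\in\cF\otimes(\fh\otimes\cG).
\]
For $h=b^*e_i\in\fh_0$ and $\Lambda\ge E$, the definition of $j_\Lambda$ gives
\[
(H-\lambda+m)P_\Lambda a(h)\Psi_n=P_\Lambda a(h)(H-\lambda)\Psi_n-P_\Lambda a((\omega-m)h)\Psi_n+j_\Lambda(h)\Psi_n .
\]
Apply $(H+1)^{-1/2}$, take the $\ell^2$ norm in $i$ and let $\Lambda\to\infty$. By \eqref{basis}, \eqref{first} and (H3),
\begin{equation}\label{shift}
\|(H+1)^{-1/2}(H-\lambda+m)\Xi\|\le C\big(\epsilon_n+\omega(1/l)-m+\theta_l(R)\big).
\end{equation}
Here $C$ does not depend on $n,l,R$, and
\[
\theta_l(R)^2=\sum_i\|w(p)b^*e_i\|^2_{L^2(\rho)}=\int d\rho(x)\int_{|y|>R}|Z_l(x-y)|^2\,dy ,
\]
where $Z_l\in L^2$ is the convolution kernel of $w(p)\zeta_l(p)$. By dominated convergence, $\theta_l(R)\to0$ as $R\to\infty$.

For each large $l$, choose $R_l$ so that \eqref{rest} holds and $\theta_l(R_l)\le1/l$. Then choose increasing indices $n_l$ for which
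\[
\Xi_l=F_{R_l}\,\zeta_l(p)\,\sa\Psi_{n_l}
\]
has norm at least $c_0$. For every $\epsilon>0$, the function $(s+1)^{-1/2}|s-\lambda+m|$ has a positive lower bound on $\{s\ge0:|s-\lambda+m|>\epsilon\}$. So \eqref{shift} shows that $\Xi_l/\|\Xi_l\|$ satisfies (a) at $\lambda-m$.

\medskip
\emph{Step 4: condition (b) is inherited.} Let $d$ be a bounded operator on $\fh$. On each particle sector,
\[
\sa^*\big(\dG(d^*d)\otimes1\big)\sa=(N-1)\,\dG(d^*d).
\]
The contraction $F_{R_l}\zeta_l(p)$ acts on the auxiliary factor $\fh$. Hence
\begin{align*}
\mathcal N_M(d,\Xi_l)^2&\le\bra\sa\Psi_{n_l},\one(N\le M)\dG(d^*d)\,\sa\Psi_{n_l}\ket\\
&=\bra\Psi_{n_l},\one(N\le M+1)(N-1)\dG(d^*d)\Psi_{n_l}\ket
\le M\,\mathcal N_{M+1}(d,\Psi_{n_l})^2 .
\end{align*}
Take $d=F_R\chi_{l'}(p)$ with $l'$ fixed, let $l\to\infty$ and then $R\to\infty$. Since $\|\Xi_l\|\ge c_0$, the normalized sequence satisfies (b). It is therefore slow at $\lambda-m$, with auxiliary space $\fh\otimes\cG$.
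\end{proof}

\subsection{Conclusion of the proof}

Proposition \ref{slow} gives $\Sigma\subset\cE\cup(\Sigma+m)$. Since $\Sigma\subset[0,\infty)$, iteration yields
\begin{equation}\label{countable}
\Sigma\subset\cE\cup\tau .
\end{equation}
This set is countable, because $\cF$ is separable. By Proposition \ref{fast} and its analogue for $\cK_-$, the restriction of $H$ to $\cK_\pm$ has countable spectrum. So $\cK_\pm$ is spanned by eigenvectors, and $\cK_\pm=\cF_{pp}$. Propositions \ref{fields} and \ref{fock} now give the first assertion.

For the second assertion, let $(\psi_n)$ be an orthonormal sequence of eigenvectors whose eigenvalues converge to $\lambda$. Time evolution changes $\psi_n$ only by a phase, so the sequence is slow at $\lambda$ by Proposition \ref{fast}. It tends weakly to zero in $\cF$, so it is not tight. By Proposition \ref{slow} and \eqref{countable}, $\lambda\in\Sigma+m\subset\tau$. This proves the statement on compact sets disjoint from $\tau$, and shows that $\overline{\cE}\subset\cE\cup\tau$. As $\cE\subset[0,\infty)$, it follows that
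\[
\overline\tau=\bigcup_{n\ge1}(\overline{\cE}+nm)\subset\tau .
\]

Finally, $H$ is unitarily equivalent to $H|_{\cF_{pp}}\otimes1+1\otimes H_0$. On $\Omega^\perp$, the operator $H_0$ is purely absolutely continuous with spectrum $[m,\infty)$. Hence $H$ has no singular continuous spectrum, $E_0=\inf\cE$, and $\spec_{ac}H=[E_0+m,\infty)$. Since $\tau\subset[E_0+m,\infty)$, the second assertion shows that the spectrum below $E_0+m$ is discrete. This proves the third assertion. \qed

\section{Appendix}

Here $w$ and $\rho$ are as in the Hypotheses.

\begin{lemma}\label{free}
Let $\sigma=\pm1$, and let $\chi\in C_c^\infty(\{\sigma k>0\})$ be real. Put $b_R^\pm=\one(\pm\sigma x>R)\chi(p)$.
\begin{enumerate}
\item If $\hat h\in C_c^\infty(\R\setminus\{0\})$, then $\int_\R\|w(p)h_t\|_{L^1(\rho)}\,dt<\infty$.
\item $\one(\pm\sigma x<0)\,\chi(p)\,e^{-it\omega}\to0$ strongly as $t\to\pm\infty$.
\item As $R\to\infty$,
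\[
\delta^\pm(R):=\bigg(\sum_i\Big(\int_0^\infty\|w(p)e^{\mp it\omega}(b_R^\pm)^*e_i\|_{L^1(\rho)}\,dt\Big)^2\bigg)^{1/2}\longrightarrow0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty(\R\setminus\{0\})$, and let $v>0$ be a lower bound for $|\omega'|$ on its support. Suppose that $L\ge\max(1,v|t|)$ and that $|z-t\omega'(k)|\ge L/2$ on this support. The higher derivatives of the phase $kz-t\omega(k)$ are $O(L)$. Three integrations by parts give
\begin{equation}\label{phase}
\Big|\int e^{ikz-it\omega(k)}f(k)\,dk\Big|\le C_fL^{-3}.
\end{equation}

(1) The function $w(p)h_t$ is bounded uniformly in $t$. By \eqref{phase}, it is $O(|t|^{-3})$ on $|x|\le v|t|/2$. Also
\[
\int_\R\rho(|x|>v|t|/2)\,dt=\frac4v\int|x|\,d\rho<\infty .
\]

(2) It suffices to consider vectors $h$ with $\hat h\in C_c^\infty(\R)$. For $\pm\sigma x<0$ and $\pm t$ large, \eqref{phase} gives $|(\chi(p)h_t)(x)|\le C(|x|+v|t|)^{-3}$. This tends to zero in $L^2$.

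(3) Let $G_t$ be the convolution kernel of $w(p)\chi(p)e^{-it\omega}$. By the inequality of Minkowski and the identity of Parseval,
\[
\delta^\pm(R)\le\int_0^\infty dt\int d\rho(x)\,\Big(\int_{\pm\sigma y>R}|G_{\pm t}(x-y)|^2\,dy\Big)^{1/2}.
\]
The last factor never exceeds $\|G_0\|_{L^2}$. Let $R\ge1$ and $|x|\le(R+vt)/2$. For $\pm\sigma y>R$ and $k$ in the support of $\chi$, the numbers $y$ and $\pm t\omega'(k)$ have the same sign. Hence
\[
|x-y\mp t\omega'(k)|\ge|y|+vt-|x|\ge\tfrac12(|y|+vt).
\]
By \eqref{phase}, the last factor is then at most $C(R+vt)^{-5/2}$. It follows that
\begin{align*}
\delta^\pm(R)&\le C\int_0^\infty\Big((R+vt)^{-5/2}+\rho\big(2|x|>R+vt\big)\Big)\,dt\\
&\le C'R^{-3/2}+C'\int(2|x|-R)_+\,d\rho(x).
\end{align*}
This tends to zero, because $\rho$ has a finite first moment.
\end{proof}

\end{document}
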